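# Damped eigenmodes near hyperbolic sets beyond the pressure condition, and a symmetric fractal uncertainty principle

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rivière proved that eigenmodes of the damped wave equation cannot fully concentrate in an $h^\nu$-neighbourhood of a hyperbolic set of negative pressure. We show, in every dimension, that the pressure condition is needed only on the part of the set that has Lagrangian tangents. On a surface this part is empty unless the set is all of $S^*M$. We also obtain a sharp concentration constant for Laplace eigenfunctions, and the resolvent bound conjectured by Nonnenmacher and Rivière. The main tool is a new fractal uncertainty principle in $\mathbb R^n$, whose hypothesis excludes only pairs of orthogonal subspaces.

## 1. Introduction

### 1.1 Setting

Let $M$ be a closed connected smooth Riemannian manifold of dimension $d\ge2$. Let $g^t$ be the Hamiltonian flow of $|\xi|^2/2$, and let $a\in C^\infty(M;\mathbb R)$. Put
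$$\ell=|\log h|,\qquad \mathcal P=-\tfrac{h^2}{2}\Delta-ih\sqrt{2z}\,a .$$
Fix $\beta\in\mathbb R$. A *family of eigenmodes* is a sequence of unit vectors $\psi=\psi_h\in L^2(M)$, $h\to0$, with $(\mathcal P-z)\psi=0$ and
$$z=\tfrac12+O(h),\qquad \beta_h:=\operatorname{Im}z/h\ \ge\ \beta-o(1/\ell).\tag{1.1}$$

Let $\Lambda\subset S^*M$ be a compact invariant hyperbolic set. As in [Ri], we use the condition
$$\sup_{\rho\in\Lambda}\Big(-\int_0^Ta(g^t\rho)\,dt\Big)\le\beta T+O(1)\qquad(T\ge0).\tag{1.2}$$
It is automatic for Laplace eigenfunctions ($a=0$, $\beta=0$).

Put $\varphi^u=-\frac12\log|\det dg^1|_{E^u}|$. We write $\Pr(S,f)$ for topological pressure, with $\Pr(\emptyset,f)=-\infty$, and $S(r)$ for the closed $r$-neighbourhood of a set $S$. For $\delta<1/2$, the class $S_\delta$ consists of the symbols supported in a fixed compact set with $\partial^\alpha p=O(h^{-\delta|\alpha|})$. The quantization $\operatorname{Op}$ is self-adjoint on real symbols.

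For $0<\nu<1/2$, a *$\nu$-cutoff* is a symbol $\Theta\in S_\nu$ with $0\le\Theta\le1$, homogeneous of degree $0$ near $S^*M$, whose restriction to $S^*M$ is supported in $\Lambda(2h^\nu)$.

### 1.2 Previous results

Rivière [Ri, Theorem 1.1] proved that (1.2) and $\Pr(\Lambda,\varphi^u)<0$ imply
$$\limsup_{h\to0}\langle\operatorname{Op}(\Theta)\psi,\psi\rangle\le c<1,$$
with an inexplicit $c$. Closed orbits had been treated in [CP, TZ, BZ, Ch].

For $a\ge0$ and a hyperbolic undamped set of negative pressure, Nonnenmacher and Rivière [Ri, Appendix] bounded the resolvent by $C(\log\tau)^2/\tau$. They conjectured the bound $C\log\tau/\tau$. This is proved in [CSVW] under the extra assumption that the undamped geodesics avoid $\operatorname{supp}a$.

Results without a pressure condition are known in special settings:

- Laplace eigenfunctions and nonnegative damping on Anosov surfaces [DJ, DJN];
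- open hyperbolic maps of a two-dimensional phase space [Va];
- Laplace eigenfunctions on real and complex hyperbolic manifolds [KM, ADM];
- smooth normally hyperbolic trapped sets [NZ2].

In their own settings these give conclusions, such as full support or a gap of fixed width, that we do not claim. To my knowledge, none of them covers general fractal hyperbolic sets in variable curvature for $d\ge3$, or general pairs $(a,\beta)$ for $d=2$.

The fractal uncertainty principle for porous subsets of $\mathbb R$ is due to Bourgain and Dyatlov [BD]. In $\mathbb R^n$, Cohen [Co1], building on Han and Schlag [HS], proved it when one set is porous on balls and the other on lines. For discrete self-similar Cantor sets, orthogonal subspaces are the only obstruction, by Cohen [Co2] and Li and Zhang [LZ]. The latter paper records a continuous principle with symmetric hypotheses as an open problem.

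### 1.3 New results

Let $K\subset S^*M$ be compact and $\rho\in K$. A closed set $Z\subset T_\rho S^*M$ is a *tangent of $K$ at $\rho$* if there are $\rho_j\to\rho$ and $r_j\to0$ such that, in a chart,
$$d(\rho_j+r_jv,K)=o(r_j)\qquad\text{for every }v\in Z.$$
For hyperbolic $K$, let $\operatorname{Lag}(K)$ be the set of $\rho\in K$ at which there are linear subspaces $V^u\subset E^u(\rho)$ and $V^s\subset E^s(\rho)$, each a tangent of $K$, with $V^u\oplus V^s$ Lagrangian in $E^u\oplus E^s$.

The *Lagrangian locus* of $\Lambda$ is
$$\mathcal L(\Lambda)=\bigcap_{\varepsilon\text{ small}}\operatorname{Lag}(K_\varepsilon),\qquad K_\varepsilon=\bigcap_{t\in\mathbb R}g^t\Lambda(\varepsilon).$$
It is a compact invariant subset of $\Lambda$. It equals $\operatorname{Lag}(\Lambda)$ if $\Lambda$ is locally maximal.

**Theorem A.** *Assume (1.2) and $\Pr(\mathcal L(\Lambda),\varphi^u)<0$. For each $0<\nu<1/2$ there is $c<1$ such that every family of eigenmodes and every $\nu$-cutoff satisfy*
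$$\limsup_{h\to0}\langle\operatorname{Op}(\Theta)\psi,\psi\rangle\le c.$$

Since $\mathcal L(\Lambda)\subset\Lambda$, this contains Rivière's theorem. In the following cases no pressure condition remains.

**Proposition 1.1.** *The set $\mathcal L(\Lambda)$ is empty in each of these cases:*

1. *$d=2$ and $\Lambda\ne S^*M$;*
2. *the curvature is $-1$ near the projection of $\Lambda$, and $\Lambda$ is locally maximal of topological dimension $<(d+1)/2$ (for instance, a horseshoe of any entropy);*
3. *$\Lambda$ is a finite union of closed orbits.*

So on any closed surface, Rivière's conclusion holds for every hyperbolic set $\Lambda\neq S^*M$ satisfying (1.2).

Let $0<\lambda_-\le\lambda_+$ be the extreme expansion rates on $\Lambda$:
$$\lambda_\pm=\pm\lim_{t\to\infty}t^{-1}\log\sup_\Lambda\|dg^{\pm t}|_{E^u}\|.$$

**Theorem B.** *If $a=0$ and $\mathcal L(\Lambda)=\emptyset$, one can take $c=(1-2\nu)^{\lambda_-/\lambda_+}$.*

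For a hyperbolic closed geodesic on a surface this gives $1-2\nu$. That value is attained in integrable examples; see [TZ] and [Ze, §5].

**Theorem C.** *Let $a\ge0$. Suppose that $\mathcal N=\{\rho\in S^*M:a(g^t\rho)=0\ \forall t\}$ is nonempty and hyperbolic, and that $\Pr(\mathcal L(\mathcal N),\varphi^u)<0$. Then for some $C$,*
$$\|(-\Delta-2ia\tau-\tau^2)^{-1}\|\le \frac{C\log\operatorname{Re}\tau}{\operatorname{Re}\tau}\qquad\text{if }\operatorname{Re}\tau\ge C,\quad|\operatorname{Im}\tau|\le\frac1{C\log\operatorname{Re}\tau}.$$

This proves the conjecture of Nonnenmacher and Rivière under a weaker hypothesis than theirs. On a surface it applies whenever $a\not\equiv0$ and $\mathcal N$ is hyperbolic. The logarithm cannot be improved, by Léautaud's lower bound [Le].

**The hypothesis of Theorem A cannot be relaxed to $\Pr\le0$.** Let $M$ be the mapping torus of a hyperbolic automorphism of $\mathbb T^2$, with the Sol metric $ds^2+e^{2s}dx^2+e^{-2s}dy^2$ (see [BDV]). Let $\Lambda$ be the graph of $ds$. The Jacobi equation along $\Lambda$ is $J''=J$, so $\Lambda$ is hyperbolic and $\varphi^u=-1$. The set $\Lambda$ is Lagrangian and has entropy $1$. Hence $\mathcal L(\Lambda)=\Lambda$ has pressure $0$. The Laplace eigenfunctions $e^{is/h}$ have asymptotically all their mass in $\Lambda(h^\nu/2)$.

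We now state the uncertainty principle. A set $X\subset\mathbb R^n$ is *$\kappa$-porous along a subspace $V$ on scales $I$* if for all $x\in\mathbb R^n$ and $r\in I$ there is $v\in V$ with $|v|\le r$ and $d(x+v,X)\ge\kappa r$. A pair $(X,Y)$ is *jointly $\kappa$-porous on scales $I$* if for every subspace $V$, including $\{0\}$ and $\mathbb R^n$, either $X$ is $\kappa$-porous along $V$ or $Y$ is $\kappa$-porous along $V^\perp$, on those scales.

**Theorem D.** *Given $n$ and $\kappa$, there are $C,\gamma>0$ with the following property. If $0<\epsilon<1$ and $(X,Y)$ is jointly $\kappa$-porous on scales $[\epsilon,1/\epsilon]$, then*
$$\|1_{X(\epsilon)}(x)\,1_{Y(\epsilon)}(D)\|_{L^2\to L^2}\le C\epsilon^\gamma .$$

The usual semiclassical form follows by rescaling, with $\epsilon=\sqrt h$. The hypothesis holds if $X$ is porous along all $k$-planes and $Y$ along all $l$-planes, where $k+l\le n+1$. The pairs $(V,V^\perp)$ show that this range is optimal. Cohen's theorem is the case $(k,l)=(n,1)$. Our proof uses no multiplier theorem, but it gives no explicit $\gamma$.

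We apply Theorem D only to tangents of the hyperbolic set at scale $\sqrt h$. This is why no regularity of the stable and unstable laminations is needed.

## 2. Proof of Theorem D

We say that closed sets converge if their distance functions converge locally uniformly, possibly to $+\infty$. Every sequence has a convergent subsequence. Porosity and joint porosity pass to limits and to subsets.

### 2.1 The support and spectrum of a distribution

**Proposition 2.1.** *Let $0\neq u\in\mathcal S'(\mathbb R^n)$, $S=\operatorname{supp}u$ and $\Sigma=\operatorname{supp}\hat u$. There are a limit $\Sigma_\infty=\lim\Sigma/\lambda_k$ with $\lambda_k\to\infty$, a subspace $V$, and points $x\in S$, $\xi\in\Sigma_\infty$ such that, as $v\to0$,*
$$d(x+v,S)=o(|v|)\quad(v\in V),\qquad d(\xi+v,\Sigma_\infty)=o(|v|)\quad(v\in V^\perp).$$

For $n=1$ this is close to Beurling's gap theorem. Step 3 below is modelled on the FBI-transform proof of the microlocal Holmgren theorem of Hörmander and Sjöstrand.

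*Proof.* For $\lambda\ge1$ consider the entire function
$$F_\lambda(z)=\langle u(x),e^{-\lambda(z-x)\cdot(z-x)/2}\rangle,\qquad z\in\mathbb C^n.$$
For $z=y-i\eta$, the test function is $e^{\lambda|\eta|^2/2}$ times a Gaussian of modulus $e^{-\lambda|x-y|^2/2}$. On the Fourier side this Gaussian has modulus $C\lambda^{-n/2}e^{-|\xi-\lambda\eta|^2/2\lambda}$. Cut it off to a small neighbourhood of $S$, respectively of $\Sigma$. Since $u$ is tempered, we get, locally uniformly as $\lambda\to\infty$,
$$\lambda^{-1}\log|F_\lambda(y-i\eta)|\le\tfrac12|\eta|^2-\tfrac12\max\{d(y,S),d(\eta,\Sigma/\lambda)\}^2+o(1).\tag{2.1}$$

*Step 1: choice of $\lambda_k$.* We use two classical facts about nonzero tempered distributions supported in $[0,\infty)$.

- The Laplace transform $L$ of such a distribution $v$ satisfies $\limsup_{\lambda\to+\infty}\lambda^{-1}\log|L(\lambda)|=-\min\operatorname{supp}v$. This follows from the Phragmén–Lindelöf and Paley–Wiener theorems.
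- The quantity $\min\operatorname{supp}$ is additive under convolution. This is Titchmarsh's theorem [Ho, Theorem 4.3.3], applied after truncation.

For $y\in\mathbb Q^n$ and a monomial $p$, let $v_{y,p}$ be the push-forward of $pu$ under $x\mapsto|x-y|^2/2$. Enumerate the nonzero ones as $v_1,v_2,\dots$. Let $L_i$ be their Laplace transforms and $t_i=\min\operatorname{supp}v_i$.

Apply the two facts to $v_1*\dots*v_k$, and use the upper bound for each factor. This gives $\lambda_k\ge k$ with
$$\lambda_k^{-1}\log|L_i(\lambda_k)|\ge-t_i-1/k\qquad(i\le k).$$

Fix $y\in\mathbb Q^n$. Suppose that every $v_{y,p}$ vanishes on $(-\infty,t)$. Then for $\chi\in C_c^\infty(-\infty,t)$, the compactly supported distribution $\chi(|x-y|^2/2)u$ annihilates all polynomials, so it is zero. Hence $\inf_p\min\operatorname{supp}v_{y,p}=d(y,S)^2/2$.

Multiplying $u$ by $x_j$ amounts to applying $z_j+\lambda^{-1}\partial_{z_j}$ to $F_\lambda$. By Cauchy's inequalities, the Laplace transform of $v_{y,p}$ is therefore at most $C_{y,p,r}\sup_{|z-y|\le r}|F_\lambda|$ in modulus. With $\phi_k=\lambda_k^{-1}\log|F_{\lambda_k}|$, we obtain
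$$\liminf_k\sup_{|z-y|\le r}\phi_k\ge-\tfrac12d(y,S)^2\qquad(y\in\mathbb Q^n,\ r>0).\tag{2.2}$$

*Step 2: the limit.* The $\phi_k$ are plurisubharmonic and locally uniformly bounded above. By (2.2) and [Ho, Theorem 4.1.9], a subsequence converges in $L^1_{loc}$ to a plurisubharmonic $\phi$, and $\limsup_k\sup_B\phi_k\le\sup_B\phi$ for compact $B$. We may also assume $\Sigma/\lambda_k\to\Sigma_\infty$. Note that $0\in\Sigma_\infty$.

By (2.2) and upper semicontinuity,
$$\phi(y)\ge-\tfrac12d(y,S)^2\qquad(y\in\mathbb R^n).\tag{2.3}$$
By (2.1) and the sub-mean inequality, everywhere in $\mathbb C^n$,
$$\phi(y-i\eta)\le\tfrac12|\eta|^2-\tfrac12\max\{d(y,S),d(\eta,\Sigma_\infty)\}^2.\tag{2.4}$$

*Step 3: normals of $S$ lie in $\Sigma_\infty$.* For each $y\in\mathbb R^n$ choose a nearest point $\pi(y)\in S$. Put $b=y-\pi(y)$, so that $d(\pi(y)+sb,S)=s|b|$ for $0\le s\le1$. The function
$$f(\omega)=\phi(\pi(y)+\omega b)+\tfrac12|b|^2\operatorname{Re}\omega^2$$
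is subharmonic on $\mathbb C$. By (2.4), $f\le0$ on the strip $0<\operatorname{Re}\omega<1$. By (2.3), $f(1/2)=0$.

The maximum principle gives $f=0$ on the strip, and upper semicontinuity gives $f(-i)\ge0$. This says that $\phi(\pi(y)-ib)\ge|b|^2/2$. By (2.4),
$$y-\pi(y)\in\Sigma_\infty\qquad\text{for every }y\in\mathbb R^n.\tag{2.5}$$

*Step 4: the subspace.* The function $\Phi(y)=\sup_{x\in S}(x\cdot y-|x|^2/2)$ is finite and convex, and $\pi(y)\in\partial\Phi(y)$. By Alexandrov's theorem [Vi, Theorem 14.25], the subdifferential of a convex function is differentiable almost everywhere, with symmetric derivative. So there are a point $y$ and a symmetric matrix $A$ with
$$\pi(y+v)=\pi(y)+Av+o(|v|).$$
Take $V=\operatorname{Ran}A$, $x=\pi(y)$ and $\xi=y-\pi(y)$. The first assertion follows at once. For $v\in V^\perp=\ker A$, (2.5) at the point $y+v$ gives $\xi+v+o(|v|)\in\Sigma_\infty$. ∎

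### 2.2 One scale

Compactness was used for a related purpose by Jaye and Mitkovski [JM].

**Lemma 2.2.** *There is $\epsilon_0=\epsilon_0(n,\kappa)\in(0,1)$ such that joint $\kappa$-porosity on scales $[\epsilon_0,1/\epsilon_0]$ implies $\|1_{X(\epsilon_0)}1_{Y(\epsilon_0)}(D)\|\le1-\epsilon_0$.*

*Proof.* Suppose not. Then there are pairs $(X_j,Y_j)$, jointly $\kappa$-porous on scales $[1/j,j]$, and unit vectors $f_j$ with spectrum in $Y_j(1/j)$, such that $f_j'=1_{X_j(1/j)}f_j$ satisfies $\|f_j-f_j'\|^2\le2/j$.

Let $\varphi_\alpha$ be the Hermite basis, and let $\mathcal H_\zeta$, $\zeta\in\mathbb R^{2n}$, be the phase-space translations. The norm
$$\|f\|_*^2=\sum_\alpha(1+|\alpha|)^{-n-1}|\langle f,\varphi_\alpha\rangle|^2$$
defines a Hilbert space continuously embedded in $\mathcal S'$. Moyal's identity $\int|\langle\mathcal H_\zeta f,\varphi_\alpha\rangle|^2d\zeta=(2\pi)^n\|f\|^2$ gives
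$$\int\big(\|\mathcal H_\zeta f_j\|_*^2+j\|\mathcal H_\zeta(f_j-f_j')\|_*^2\big)\,d\zeta<C_n\int|\langle\mathcal H_\zeta f_j,\varphi_0\rangle|^2\,d\zeta .$$

Choose $\zeta_j$ at which the integrands satisfy the same strict inequality. Divide $\mathcal H_{\zeta_j}f_j$ and $\mathcal H_{\zeta_j}f_j'$ by $\langle\mathcal H_{\zeta_j}f_j,\varphi_0\rangle$. Along a subsequence, both converge weakly to the same $u\in\mathcal S'$, and $\langle u,\varphi_0\rangle=1$.

The support of $u$ lies in a limit of translates of $X_j$, and its spectrum lies in a limit of translates of $Y_j$. So $(S,\Sigma)$ is jointly $\kappa$-porous on all scales, and hence so is $(S,\Sigma_\infty)$. This contradicts Proposition 2.1. ∎

### 2.3 Iteration

This step follows [BD]. We may assume $\epsilon\le\epsilon_0^2/2$. Lemma 2.2, applied to $(\epsilon_0X/r,\ rY/\epsilon_0)$, gives
$$\|1_{X(r)}1_{Y(\epsilon_0^2/r)}(D)\|\le1-\epsilon_0\qquad(\epsilon\le r\le1).\tag{2.6}$$

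Fix a Schwartz function $\varphi\ge0$ with integral $1$ and spectrum in the unit ball, and write $\varphi_s=s^{-n}\varphi(\cdot/s)$. Choose $L\ge4/\epsilon_0^2$ with $\eta:=\int_{|x|>L/4}\varphi<\epsilon_0/2$. Put $r_j=L^{-2j}$ and $\Psi_j=1_{X(r_j/2)}*\varphi_{r_j/L}$. Then $0\le\Psi_j\le1$, $\Psi_j\ge1-\eta$ on $X(r_j/4)$, and $\Psi_j\le\eta$ outside $X(r_j)$.

Let $f_1$ have spectrum in $Y(\epsilon)$, and put $f_{j+1}=\Psi_jf_j$. The spectrum of $f_j$ lies in $Y(\epsilon+2/(Lr_j))\subset Y(\epsilon_0^2/r_j)$. Let $J$ be the last index with $r_J\ge4\epsilon$. By (2.6), $\|f_{j+1}\|\le(1-\epsilon_0+\eta)\|f_j\|$ for $j\le J$. Hence
$$\|1_{X(\epsilon)}f_1\|\le(1-\eta)^{-J}\|f_{J+1}\|\le\Big(\frac{1-\epsilon_0+\eta}{1-\eta}\Big)^J\|f_1\|.$$
The ratio is less than $1$, and $J=|\log\epsilon|/(2\log L)+O(1)$. This proves Theorem D. ∎

## 3. Hyperbolic sets

We use the standard stable manifold and shadowing theory [FH]. Fix $0<\lambda<\lambda_-$. For small $\varepsilon$, the sets
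$$K=K_\varepsilon\subset K'=K_{2\varepsilon}$$
are hyperbolic, with contraction and expansion rates greater than $\lambda$. We identify $E^u(\rho)$ with $\mathbb R^{d-1}$ by an orthonormal basis, and $E^s(\rho)$ with $\mathbb R^{d-1}$ by the symplectically dual basis. Then every $V\oplus V^\perp$ is Lagrangian.

### 3.1 Tangents

Tangents do not depend on the chart. They are preserved by translations, dilations and $dg^t$. By a diagonal argument, a limit of tangents at points $\rho_k\to\rho$ is a tangent at $\rho$. In particular $\operatorname{Lag}(K')$ is compact and invariant.

**Lemma 3.1.** *Let $O\subset K\setminus\operatorname{Lag}(K')$ be compact. There is $\kappa>0$ with the following property. Suppose that $K\ni\rho_j\to\rho\in O$, $r_j\to0$ and $(K-\rho_j)/r_j\to Z$. Let $X,Y$ be the closures of the projections of $Z$ to $E^u(\rho)$ and $E^s(\rho)$. Then $(X,Y)$ is jointly $\kappa$-porous on all scales.*

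*Proof.* Let $v\in Z$, so that $v=\lim(\sigma_j-\rho_j)/r_j$ with $\sigma_j\in K$. The point $W^u_{loc}(\rho_j)\cap W^{cs}_{loc}(\sigma_j)$ equals $\rho_j+r_jv^u+o(r_j)$, where $v^u$ is the unstable component of $v$. Its whole orbit stays within $o(1)$ of $K$, so it belongs to $K'$. Thus $X$ is a tangent of $K'$ at $\rho$, and so is $Y$.

Suppose that $\kappa=k^{-2}$ fails for each $k$. After translating and dilating, we get points of $O$, subspaces $V_k$, and tangents $X_k\subset E^u$, $Y_k\subset E^s$ of $K'$ at these points, with
$$V_k\cap B(0,k)\subset X_k(1/k),\qquad V_k^\perp\cap B(0,k)\subset Y_k(1/k).$$
A subsequential limit gives a point of $O\cap\operatorname{Lag}(K')$, a contradiction. ∎

*Proof of Proposition 1.1.* In case 3, $K=\Lambda$, and every tangent lies in a line parallel to the flow. So $\operatorname{Lag}(K)=\emptyset$.

In cases 1 and 2, suppose that $\operatorname{Lag}(K)\ne\emptyset$. Reversing time if necessary, some $V\subset E^u(\rho)$ of dimension $k\ge(d-1)/2$ is a tangent of $K$. We may take the centres $\rho_j$ in $K$. Local unstable manifolds are curves in case 1 and pieces of flat horospheres in case 2. Let $D_j\subset W^u_{loc}(\rho_j)$ be a flat $k$-disc with centre $\rho_j$, radius $r_j$ and direction tending to $V$.

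Each $p\in D_j$ is within $o(r_j)$ of some $\sigma\in K$, hence within $o(r_j)$ of $p'=W^u_{loc}(\rho_j)\cap W^{cs}_{loc}(\sigma)$. The forward orbit of $p'$ stays within $o(1)$ of $K$. Flow $D_j$ forward until it has a fixed small size. The flow acts with bounded distortion in case 1 and by similarities in case 2, so the images of $p$ and $p'$ are $o(1)$ apart. In the limit, $K$ contains an embedded $k$-disc lying in an unstable manifold.

In case 2, the flow-out of this disc has dimension $k+1\ge(d+1)/2$ and lies in $K=\Lambda$. This is a contradiction.

In case 1, the disc is an unstable arc. The local centre-stable manifolds of its points fill an open set, by invariance of domain. Every point of this open set is forward asymptotic to $K$, so its recurrent points lie in $K$. These are dense by Poincaré recurrence. Thus $K$ has nonempty interior.

If $p\in\operatorname{int}K$ is recurrent in both time directions, every orbit asymptotic to that of $p$ enters the invariant set $\operatorname{int}K$. So the stable and unstable manifolds of $p$ lie in $\operatorname{int}K$. By continuity, $\overline{\operatorname{int}K}$ contains the local unstable and centre-stable manifolds of all its points. It is therefore open, and $K=S^*M$. This is false for small $\varepsilon$, because $\Lambda\ne S^*M$. ∎

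### 3.2 An escape function

For a sequence $(\rho_j)$ in $S^*M$, write $\delta_j=d(\rho_{j+1},g^1\rho_j)$.

**Lemma 3.2.** *There are $r_0,C>0$ such that every sequence $(\rho_j)_{j\in\mathbb Z}$ in $\Lambda(r_0)$ satisfies $d(\rho_0,K)\le C\sum_je^{-\lambda|j|}\delta_j$.*

*Proof.* On each side of $0$, stop at the first jump larger than $r_0$, if there is one, and continue along the orbit of a nearest point of $\Lambda$. The new jump is at most $Cr_0$, hence at most $C$ times the old one. So we may assume that all $\delta_j\le Cr_0$.

Given $\eta>0$, take $r_0$ small. The shadowing theorem gives points $\sigma_j=g^{t_j}\sigma$ with $d(\sigma_j,\rho_j)=O(\eta)$ and $t_{j+1}-t_j=1+O(\eta)$. If $\eta\ll\varepsilon$, then $\sigma\in K$. Adjust the $t_j$ so that $\rho_j=\exp_{\sigma_j}x_j$ with $x_j\in E^u\oplus E^s$. Taylor's formula for the Poincaré maps between these sections gives
$$|x_{j+1}-dg^{t_{j+1}-t_j}x_j|\le C(\delta_j+\eta|x_j|).$$
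The sequence $(x_j)$ is bounded. Solve forward for its stable part and backward for its unstable part. For some $\lambda_1>\lambda$ and $C$, both independent of small $\eta$, this gives
$$|x_j|\le C\sum_ie^{-\lambda_1|i-j|}(\delta_i+\eta|x_i|).$$
Multiply by $e^{-\lambda|j|}$, sum over $j$, and absorb the last term. ∎

For $R\ge1$ put
$$\phi=\min\big\{1,\ d(\cdot,K)/(R\sqrt h)\big\}.$$
Escape functions at scale $\sqrt h$ go back to Sjöstrand; see [SZ]. The supremum formula below is borrowed from the construction of sub-actions in ergodic optimization.

**Lemma 3.3.** *Let $\sqrt h\le r\le r_0$. There is a function $G$ on $S^*M$ with*
$$0\le G\le H:=\frac2\lambda\log\frac r{\sqrt h}+C,\qquad\operatorname{Lip}G\le\frac C{R\sqrt h},\qquad G\circ g^1\le G-\phi\ \text{ on }\Lambda(r).$$
*The constant $C$ does not depend on $h$, $r$ or $R$.*

*Proof.* Extend a finite sequence $\rho_0,\dots,\rho_k\in\Lambda(r)$ at both ends by orbits in $\Lambda$, using two jumps of size $O(r)$. Apply Lemma 3.2 at each index. With $L=C/(R\sqrt h)$,
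$$\sum_{j=0}^k\phi(\rho_j)\le2\sum_{j\ge0}\min\{1,Cre^{-\lambda j}/\sqrt h\}+L\sum_{0\le j<k}\delta_j\le H+L\sum_{0\le j<k}\delta_j .$$
Let $G(\rho)$ be the positive part of the supremum, over all such finite sequences, of
$$\sum_{j=0}^k\phi(\rho_j)-L\,d(\rho,\rho_0)-L\sum_{0\le j<k}\delta_j .$$
Then $0\le G\le H$ and $G$ is $L$-Lipschitz. Let $\rho\in\Lambda(r)$. The one-point sequence gives $G(\rho)\ge\phi(\rho)$. We may also put $\rho$ in front of any sequence competing for $G(g^1\rho)$. Together these give $G(\rho)\ge\phi(\rho)+G(g^1\rho)$. ∎

## 4. Wave packets

Write $U^t=e^{ith\Delta/2}$ and $\mathcal U^t=e^{-it(\mathcal P-z)/h}$. The letter $\vartheta$ denotes real phases whose values do not matter.

For $\rho=(x,\xi)\in T^*M$ and $\varphi\in\mathcal S(T_xM)$, put
$$e_\rho[\varphi](\exp_xv)=h^{-d/4}\chi_0(|v|)\,e^{i\xi\cdot v/h}\varphi(v/\sqrt h),$$
where $\chi_0=1$ near $0$ and $\chi_0$ is supported below the injectivity radius. Let $\varphi_0$ be the normalized Gaussian and $e_\rho=e_\rho[\varphi_0]$. Define $\mathsf T:L^2(M)\to L^2(T^*M)$ by $\mathsf Tu(\rho)=(2\pi h)^{-d/2}\langle u,e_\rho\rangle$.

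We use three standard facts about coherent states [CR, PU, Zw]. They hold uniformly for $\rho$ in compact sets and $t$ bounded.

**(W1)** $\mathsf T^*\mathsf T=1+O(h)$. For $p\in S_\delta$, $\mathsf T\operatorname{Op}(p)=p\,\mathsf T+O(h^{1/2-\delta})$ in operator norm.

**(W2)** Let $\mathcal M$ denote the metaplectic representation. For all $\rho'$ and $k$,
$$U^te_\rho=e^{i\vartheta}e_{g^t\rho}[\mathcal M(d_\rho g^t)\varphi_0]+O(\sqrt h),\qquad|\langle U^te_\rho,e_{\rho'}\rangle|\le C_k\big(1+d(g^t\rho,\rho')/\sqrt h\big)^{-k}.$$

**(W3)** Suppose $\rho'=\rho+\sqrt h\,\zeta$ in the canonical coordinates induced by normal coordinates at $x$. Then $e_{\rho'}[\varphi]=e^{i\vartheta}e_\rho[\mathcal H_\zeta\varphi]+o(1)$, uniformly for $\zeta$ bounded and $\varphi$ bounded in $\mathcal S$.

Call a bounded family $u$ *on-shell* if $(h^2\Delta+1)u=O(\sqrt h)$. By ellipticity and (W1), such a family satisfies
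$$\int\min\{1,\big||\xi|-1\big|\}^2\,|\mathsf Tu|^2=O(h).\tag{4.1}$$
Let $m_u$ be the radial projection of the measure $|\mathsf Tu|^2d\rho$ to $S^*M$.

In the rest of this section and in §5, $\psi$ is a family of unit vectors satisfying (1.1) and
$$(\mathcal P-z)\psi=o(h/\ell).\tag{4.2}$$
It is on-shell, and $|\beta_h|\le\|a\|_\infty+o(1)$. Write $m=m_\psi$. For a $\nu$-cutoff, $\langle\operatorname{Op}(\Theta)\psi,\psi\rangle=m(\Theta)+o(1)$. Put
$$w_t=\exp\Big(-2t\beta_h-2\int_0^ta\circ g^s\,ds\Big),\qquad \mathsf U_t=\mathsf TU^t\mathsf T^*.$$
Let $E(F)$ denote an error of size $O(\sqrt h)\operatorname{Lip}F+o(1/\ell)\sup|F|$, uniformly in $F$.

**Lemma 4.1.** *Fix $t\in\mathbb R$. Let $F$ be Lipschitz and supported in $\{\frac12\le|\xi|\le2\}$, and let $f$ be Lipschitz on $S^*M$. Both may depend on $h$. Then*
$$F\,\mathsf T\psi=e^{i\vartheta}\,\mathsf U_t\big((F\circ g^t)\sqrt{w_t}\,\mathsf T\psi\big)+E(F),\tag{4.3}$$
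$$\int F|\mathsf T\psi|^2=\int w_t\,(F\circ g^t)|\mathsf T\psi|^2+E(F),\qquad m(f)=m(w_t\,f\circ g^t)+E(f).\tag{4.4}$$
*For every on-shell family $u$,*
$$m_{U^tu}(f)=m_u(f\circ g^t)+E(f).\tag{4.5}$$

*Proof.* The operator $F\mathsf U_t-\mathsf U_t(F\circ g^t)$ has kernel $(F(\rho')-F(g^t\rho))\mathsf U_t(\rho',\rho)$. By (W2) and Schur's test, its norm is $O(\sqrt h)\operatorname{Lip}F$. With (W1) this gives
$$F\mathsf TU^tu=\mathsf U_t\big((F\circ g^t)\mathsf Tu\big)+E(F).$$
Pairing with $\mathsf TU^tu$ gives $\int F|\mathsf TU^tu|^2=\int(F\circ g^t)|\mathsf Tu|^2+E(F)$.

Take for $F$ the homogeneous extension of $f$, cut off in $|\xi|$. Flowing at speed $|\xi|$ instead of $1$ costs only $E(f)$, by (4.1). This proves (4.5).

By Duhamel's formula, $\psi=\mathcal U^t\psi+o(1/\ell)$. The fixed-time damped Egorov theorem [Ri, §4.1] says that $\mathcal U^t=e^{i\vartheta}U^t\operatorname{Op}(\sqrt{w_t})+O(h)$ microlocally near $S^*M$. Hence
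$$\mathsf TU^{-t}\psi=e^{i\vartheta}\sqrt{w_t}\,\mathsf T\psi+o(1/\ell).$$
Taking $u=U^{-t}\psi$ above gives (4.3) and (4.4). ∎

## 5. Mass at distance $\sqrt h$ requires a Lagrangian tangent

Let $\Omega_R=\{\rho\in T^*M:d(\rho,K)\le R\sqrt h\}$.

**Lemma 5.1.** *Let $O'\subset T^*M$ be compact and disjoint from $\operatorname{Lag}(K')$. Fix $R$, and put $A_\pm=U^{\pm t}\mathsf T^*1_{\Omega_R\cap g^{\mp t}O'}$. Then*
$$\lim_{t\to+\infty}\limsup_{h\to0}\|A_-^*A_+\|=0 .$$

*Proof. Localization.* Fix $t$, and then a large $L$. On its domain, the kernel of $A_-^*A_+$ is $(2\pi h)^{-d}\langle U^te_\rho,U^{-t}e_{\rho'}\rangle$. Partition $O'$ into the Voronoi cells of a maximal $L\sqrt h$-separated set. Split the kernel into blocks according to the cells containing $g^t\rho$ and $g^{-t}\rho'$.

By (W2) and Schur's test, pairs of cells more than $L\sqrt h$ apart contribute $O_t(1/L)$ in total. Each cell has at most $C_d$ cells within distance $L\sqrt h$. So it suffices to show that, for any sequence of blocks with neighbouring cells, the upper limit of the norms is at most $Ce^{-ct}$ for $t\ge t_0(R)$, with constants independent of $L$.

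*The limit operator.* We may assume that the blocks are nonzero. Choose $\rho_h\in K$ within $O_{t,L}(\sqrt h)$ of the two cells. Along a subsequence, $\rho_h\to\rho_*\in K\cap O'$ and $(K-\rho_h)/\sqrt h\to Z$. Let $S_\pm$ be the differential of $g^{\pm t}$ at $g^{\mp t}\rho_*$, and put
$$\varphi_\pm=\mathcal M(S_\pm)\varphi_0,\qquad Z_\pm=Z+S_\pm B(0,2R).$$

Use the variables $\zeta=(g^t\rho-\rho_h)/\sqrt h$ and $\zeta'=(g^{-t}\rho'-\rho_h)/\sqrt h$. They stay bounded, and for small $h$ they lie in $Z_+$ and $Z_-$ respectively. By (W2) and (W3), the rescaled kernel is
$$(2\pi)^{-d}\langle\mathcal H_\zeta\varphi_+,\mathcal H_{\zeta'}\varphi_-\rangle+o(1)$$
uniformly, up to a unimodular factor in each variable. The upper limit of the block norms is therefore at most $\|\mathcal A_-^*\mathcal A_+\|$, where
$$\mathcal A_\pm F=(2\pi)^{-d/2}\int_{Z_\pm}F(\zeta)\,\mathcal H_\zeta\varphi_\pm\,d\zeta,\qquad\|\mathcal A_\pm\|\le1 .$$

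*Use of Theorem D.* We have an invariant splitting $T_{\rho_*}T^*M=E^u\oplus E^s\oplus E^0$, where $E^0$ is spanned by the flow and radial directions. Choose linear symplectic coordinates in which $x\in E^u$ and $\xi\in E^s$ are conjugate, as in §3. This change is implemented by a unitary metaplectic operator.

The linear maps $\xi\circ S_+$ and $x\circ S_-$ have norm $O(e^{-\lambda t})$. Put $\epsilon=e^{-\lambda t/2}$, and let $X,Y$ be as in Lemma 3.1. For $t\ge t_0(R)$,
$$Z_+\subset\{\xi\in Y(\epsilon)\},\qquad\|D_x\varphi_+\|\le C\epsilon^2.$$
Let $\omega$ be the probability distribution of $D_x$ in the state $\varphi_+$. Enlarging $Z_+$ to $\{\xi\in Y(\epsilon)\}$ and using Plancherel's theorem gives
$$\mathcal A_+\mathcal A_+^*\le(1_{Y(\epsilon)}*\omega)(D_x).$$
By Chebyshev's inequality, $\|(1-1_{Y(2\epsilon)}(D_x))\mathcal A_+\|\le C\epsilon$. In the same way, $\|(1-1_{X(2\epsilon)}(x))\mathcal A_-\|\le C\epsilon$. Lemma 3.1 and Theorem D now give $\|\mathcal A_-^*\mathcal A_+\|\le C(\epsilon^\gamma+\epsilon)$. ∎

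**Proposition 5.2.** *Let $\Lambda_1\subset K$ be a compact invariant set satisfying (1.2). Let $q\ge0$ be continuous on $S^*M$ and vanish on $\operatorname{Lag}(K')$. Then for every fixed $R$ and every $r_h\to0$,*
$$m\big(q\,1_{K(R\sqrt h)\cap\Lambda_1(r_h)}\big)\to0 .$$

*Proof.* Pass to a subsequence along which $\beta_h$ converges and $1_{\Omega_R}|\mathsf T\psi|^2d\rho\rightharpoonup\mu_R$ for every integer $R$. We keep the notation $w_t$ for the limit weights. The measures $\mu_R$ increase to a measure $\mu$ on $K$ of mass at most $1$. By (4.1) and inner regularity, it suffices to prove $\mu(O)=0$ for each compact $O\subset\Lambda_1\setminus\operatorname{Lag}(K')$.

*The weights are bounded in both time directions.* Let $0\le\chi_R\le1$ equal $1$ on $\Omega_R$, vanish outside $\Omega_{2R}$, and have Lipschitz constant at most $1/(R\sqrt h)$. For fixed $t$,
$$1_{\Omega_{R/C_t}}\le\chi_R\circ g^t\le1_{\Omega_{C_tR}}.$$
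Apply (4.4) to $f\chi_R$ with $f$ smooth. Let $h\to0$ and then $R\to\infty$. This gives $\mu(f)=\mu(w_t\,f\circ g^t)$, which extends to bounded Borel $f$.

On $\Lambda_1$, the function $v=\sup_{t\ge0}w_t$ satisfies $1\le v\le C$, by (1.2). For $t\ge0$ we have $w_t\,v\circ g^t\le v$. Both sides have the same integral over $\Lambda_1$, so they agree almost everywhere. Since $w_{-t}=1/(w_t\circ g^{-t})$, we get, for every $t\in\mathbb R$,
$$C^{-1}\le w_t\le C\qquad\mu\text{-almost everywhere on }\Lambda_1.\tag{5.1}$$

*Conclusion.* Let $O'$ be a compact neighbourhood of $O$ disjoint from $\operatorname{Lag}(K')$. Let $0\le\chi\le1$ be smooth, supported in $O'$, and equal to $1$ on $O$. Put
$$F_\pm=1_{\Omega_R}(\chi\circ g^{\pm t})\sqrt{w_{\pm t}}\,\mathsf T\psi .$$
Then $\limsup\|F_\pm\|^2\le\mu(w_{\pm t})\le1$. Hence
$$|\langle\mathsf U_tF_+,\mathsf U_{-t}F_-\rangle|\le\|A_-^*A_+\|+o(1).$$
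For $R'\ge C_tR$, (4.3) gives
$$\limsup_{h\to0}\|\chi\chi_{R'}\mathsf T\psi-e^{i\vartheta}\mathsf U_{\pm t}F_\pm\|\le O_t(1/R')+\big[(\mu-\mu_R)(w_{\pm t}\,\chi^2\circ g^{\pm t})\big]^{1/2}.$$
Also $\liminf\|\chi\chi_{R'}\mathsf T\psi\|^2\ge\mu_{R'}(O)$.

Take the inner product of the two approximations to $\chi\chi_{R'}\mathsf T\psi$. Let $R'\to\infty$, and then let $\chi$ decrease to $1_O$. By (5.1),
$$\mu(O)\le\limsup_{h\to0}\|A_-^*A_+\|+C\|\mu-\mu_R\|^{1/2},$$
with $C$ independent of $t$ and $R$. Let $t\to\infty$ using Lemma 5.1, and then let $R\to\infty$. ∎

From now on, $o_*(1)$ denotes a quantity with $\lim_{R\to\infty}\limsup_{h\to0}|\cdot|=0$.

## 6. Proof of Theorem B

Here $z$ is real, $w_t=1$, and we may take $\beta=0$. By compactness we can choose $\varepsilon$ so small that $\operatorname{Lag}(K')=\emptyset$. Fix $\lambda'>\lambda_+$. Choose an integer $T$ such that, for $\rho\notin\Lambda$ close to $\Lambda$,
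$$|\log d(g^T\rho,\Lambda)-\log d(\rho,\Lambda)|\le\lambda'T .$$

Put $F(\nu)=m(\Lambda(h^\nu))$, and fix $0<\nu'<\nu<1/2$. Let $G$ and $H$ be given by Lemma 3.3 with $r=h^{\nu'}$, so that $H=(1-2\nu')\ell/\lambda+C$.

For a large constant $C_T$, let $\theta=1$ on $\Lambda(C_Th^\nu)$ and $\theta=0$ outside $\Lambda(h^{\nu'}/C_T)$, with $\theta$ affine in $\log d(\cdot,\Lambda)$ in between. Then
$$|\theta-\theta\circ g^T|\le\frac{\lambda'T+o(1)}{(\nu-\nu')\ell}\,1_{\Lambda(h^{\nu'})\setminus\Lambda(h^\nu)} .$$

Let $f=\theta\,(G-H/2)$. By (4.4), $m(f-f\circ g^T)=o_*(1)$. On the other hand, Lemma 3.3 gives
$$f-f\circ g^T\ge\theta\sum_{j=0}^{T-1}\phi\circ g^j-\frac H2\,|\theta-\theta\circ g^T| .$$
By Proposition 5.2 with $q=1$, we have $m(\theta(1-\phi\circ g^j))\to0$. Therefore
$$F(\nu)\le\frac{\lambda'(1-2\nu')}{2\lambda(\nu-\nu')}\big(F(\nu')-F(\nu)\big)+o_*(1).$$
Since $F$ does not depend on $R$, this gives
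$$\Big(1+\frac\lambda{\lambda'}\,\frac{2(\nu-\nu')}{1-2\nu'}\Big)\limsup F(\nu)\le\limsup F(\nu').$$

Multiply these inequalities along finer and finer subdivisions of $(0,\nu]$. We obtain
$$\limsup F(\nu)\le\exp\Big(-\frac\lambda{\lambda'}\int_0^\nu\frac{2\,ds}{1-2s}\Big)=(1-2\nu)^{\lambda/\lambda'} .$$
Let $\lambda\to\lambda_-$ and $\lambda'\to\lambda_+$. For a $\nu$-cutoff, $m(\Theta)\le F(\nu')$ for every $\nu'<\nu$ and small $h$. The theorem follows. ∎

## 7. Proofs of Theorems A and C

We treat two cases together.

- **Case I.** The setting of Theorem A.
- **Case II.** Here $a\ge0$, $\Lambda=\mathcal N$ is as in Theorem C, $\beta=0$, $z=\frac12$, and $\psi$ satisfies (4.2).

In both cases $\mathcal U^t\psi=\psi+o(1)$ for $0\le t=O(\ell)$. In Case II this follows from Duhamel's formula, since $\mathcal U^t$ is a contraction.

Trajectories that stay mostly near $\mathcal L(\Lambda)$ will be handled by the dispersive estimate, as in [An, Ri]. The others will be handled by Proposition 5.2.

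### 7.1 A penalty away from the Lagrangian locus

There are a smooth function $q:S^*M\to[0,1]$ vanishing near $\mathcal L(\Lambda)$, and constants $s,P_0>0$, such that
$$\Pr(\Lambda,\ \varphi^u-a-\beta-sq)<-4P_0 .\tag{7.1}$$

To see this, take $q_j$ vanishing near $\mathcal L(\Lambda)$ and equal to $1$ outside its $1/j$-neighbourhood. Suppose that $\Pr(\Lambda,\varphi^u-jq_j)\ge0$ for all $j$. The corresponding equilibrium measures give $q_j$ an integral $O(1/j)$, so they accumulate on a measure carried by $\mathcal L(\Lambda)$. Entropy is upper semicontinuous on a hyperbolic set. Hence $\Pr(\mathcal L(\Lambda),\varphi^u)\ge0$, a contradiction. Finally, by (1.2), adding $-a-\beta$ does not increase the pressure.

Choose $\varepsilon$ so small that $q=0$ on $\operatorname{Lag}(K')$. Extend $q$ homogeneously, and put $Q_t=\int_0^tq\circ g^{t'}dt'$.

### 7.2 The estimates taken from [Ri]

We use the partition of [Ri, §§2.2, 3.1]. Let $\tilde\Lambda$ be a thin radial thickening of $\Lambda$. Cover it by open sets of small diameter $\eta\ll r_0$. Refine the cover $n_0$ times under $g^1$, and extract a subcover $(V_\alpha)_{\alpha\in W}$ whose members meet $\tilde\Lambda$. Put
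$$J_\alpha=\sup_{V_\alpha\cap\tilde\Lambda}\exp\int_0^{n_0}(\varphi^u-a-\beta)\circ g^t\,dt,\qquad q_\alpha=\inf_{V_\alpha}Q_{n_0}.$$
By (7.1) and the definition of pressure through open covers, for small $\eta$ and large $n_0$ we can arrange that
$$\sum_{\alpha\in W}J_\alpha e^{-sq_\alpha}\le e^{-3P_0n_0}.\tag{7.2}$$

Take nonnegative $P_\alpha\in C_c^\infty(V_\alpha)$ whose sum $P_W$ is at most $1$ and equals $1$ near $\Lambda$. Let $\pi_\alpha$ be their quantizations. Put $n=\lfloor\kappa_0\ell\rfloor$ and $N=nn_0$, with $\kappa_0>0$ small. For a word $\gamma\in W^p$ put
$$\Pi_\gamma=\mathcal U^{n_0}\pi_{\gamma_{p-1}}\cdots\,\mathcal U^{n_0}\pi_{\gamma_0}.$$
For $\gamma\in W^n$ and $\mathcal X\subset W^n$ put
$$\tilde P_\gamma=\prod_{j<n}P_{\gamma_j}\circ g^{jn_0-N},\qquad\tilde P_{\mathcal X}=\sum_{\gamma\in\mathcal X}\tilde P_\gamma,\qquad p_{\mathcal X}=\sqrt{w_N}\;\tilde P_{\mathcal X}\circ g^N .$$

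The following estimates hold for small $\eta$ and $\kappa_0$. Their proofs do not use a pressure condition.

**(R1)** (The hyperbolic dispersive estimate, [Ri, §3.2.2], after [An, NZ1].) For fixed $k\geq 2$ and $\Gamma\in W^{kn}$,
$$\|\Pi_\Gamma\|\le C_kh^{-d/2}e^{C\eta kN}\prod_jJ_{\Gamma_j}.$$
Here $C$ is independent of $\eta$, and we take $C\eta\le P_0$.

**(R2)** ([Ri, §4.2].) There are $c>0$ and $\delta<1/2$ such that, uniformly in $\mathcal X$, we have $\tilde P_{\mathcal X}\in S_\delta$ and
$$\sum_{\gamma\in\mathcal X}\Pi_\gamma=\operatorname{Op}(\tilde P_{\mathcal X})\,\mathcal U^N+O(h^c)=e^{i\vartheta}U^N\operatorname{Op}(p_{\mathcal X})+O(h^c).$$

**(R3)** ([Ri, §3.1.3].) Under (1.2), if $\operatorname{supp}\tilde P_\gamma$ meets $\Lambda(2h^\nu)$, then $w_N\le C$ on $g^{-N}\operatorname{supp}\tilde P_\gamma$.

### 7.3 The main estimate

In Case I, let $\mathcal G$ be the set of $\gamma\in W^n$ with $\Theta\tilde P_\gamma\not\equiv0$ on $S^*M$. In Case II, put $\mathcal G=W^n$ and $\Theta=\tilde P_{W^n}$. For small $\kappa_0$ and $0\le j\le N$, the following hold on $S^*M$.

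- The function $\Theta\circ g^j$ is supported in $\Lambda(h^{\nu/2})$ in Case I, and in $\Lambda(r_0)$ in Case II.
- We have $\Theta\le\tilde P_{\mathcal G}\le1$. In Case I this uses $P_W=1$ near $\Lambda$.
- We have $w_j\le C_2$ on $\operatorname{supp}(\Theta\circ g^j)$. In Case I this follows from (1.1) and (1.2), because the orbit segment stays within $h^{\nu/2}$ of a single orbit of $\Lambda$. In Case II, $w_j\le1$.

**Proposition 7.1.** *In both cases $\liminf m(1-\Theta)\ge c_0$, where $c_0>0$ does not depend on the family $\psi$.*

*Proof.* Define
$$\mathcal X=\Big\{\gamma\in\mathcal G:\ s\sum_jq_{\gamma_j}\le P_0N\Big\},\qquad B=e^{i\vartheta}U^N\operatorname{Op}(p_{\mathcal X}),$$
with the phase from (R2). By (R3) in Case I, and by $w_N\le1$ in Case II, we have $|p_{\mathcal X}|\le C_1$ for some $C_1\ge1$, and $p_{\mathcal X}\in S_\delta$. So $B$ is uniformly bounded. It preserves on-shell families, because $[h^2\Delta,\operatorname{Op}(p_{\mathcal X})]=O(h^{1-\delta})$.

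By (R1), (R2) and (7.2),
$$\|B^k\|\le C_kh^{-d/2}e^{2P_0kN}\Big(\sum_\alpha J_\alpha e^{-sq_\alpha}\Big)^{kn}+o(1)\le C_kh^{-d/2}e^{-P_0kN}+o(1).$$
Fix $k$ so large that $\|B^k\|\to0$.

Let $G$ be given by Lemma 3.3 with $r=r_0$. Let $A$ be a large constant, chosen at the end, and put $\sigma=A/N$. Then $0\le\sigma G\le C_3A$, with $C_3$ independent of $A$ and $R$. Define the norm
$$\|u\|_G^2=m_u(e^{\sigma G}).$$

*Step 1.* We claim that for every on-shell family $u$,
$$\|Bu\|_G\le C_1\|u\|_G+o_*(1).\tag{7.3}$$
The point is that $C_1$ does not depend on $A$.

Put $u_j=U^j\operatorname{Op}(p_{\mathcal X})u$ for $0\le j\le N$. These vectors are uniformly on-shell. By (W1), $\|u_0\|_G\le C_1\|u\|_G+o(1)$. By Egorov's theorem up to time $N$ and (W1), the measure $m_{u_j}$ has mass $O(h^c)$ outside $\Lambda(r_0)$, for some $c>0$.

On $\Lambda(r_0)$ we have $G\circ g^1\le G$. Also $\operatorname{Lip}e^{\sigma G}=O_A(\sigma/(R\sqrt h))$. So (4.5) gives
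$$\|u_{j+1}\|_G^2\le\|u_j\|_G^2+\sigma\,o_*(1),$$
uniformly in $j$. Summing over $j<N$ proves (7.3).

*Step 2.* Let $\Theta'=\min\{\Theta,\tilde P_{\mathcal G\setminus\mathcal X}\}$ on $S^*M$. We claim that
$$m(\Theta'e^{\sigma G})\le C_2e^{-AP_0/s}\|\psi\|_G^2+o_*(1).\tag{7.4}$$

For $0\le j\le N$ put
$$f_j=(\Theta'\circ g^j)\,w_j\,e^{-\sigma Q_j}\,e^{\sigma G}.$$
These functions are $O_A(1)$. For small $\kappa_0$, their Lipschitz constants are $O_A(h^{-\delta'}+\sigma/(R\sqrt h))$, for some $\delta'<1/2$. Thus $E(f_j)=\sigma\,o_*(1)$.

By Lemma 3.3, and since $0\le Q_1\le1$,
$$w_1\,f_j\circ g^1=f_{j+1}\,e^{\sigma(Q_1+G\circ g^1-G)}\le f_{j+1}\,e^{\sigma(Q_1-\phi)}\le f_{j+1}\big(1+2\sigma Q_1(1-\phi)\big).$$
The function $Q_1$ vanishes on $\operatorname{Lag}(K')$, and $1-\phi$ is supported in $K(R\sqrt h)$. Apply Proposition 5.2, with $\Lambda_1=\Lambda$ in Case I and $\Lambda_1=K$ in Case II. It gives $m(f_{j+1}Q_1(1-\phi))\to0$, uniformly in $j$.

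By (4.4), $m(f_j)\le m(f_{j+1})+\sigma\,o_*(1)$. Summing gives $m(f_0)\le m(f_N)+o_*(1)$. By the definition of $\mathcal X$, we have $Q_N\ge P_0N/s$ wherever $f_N\ne0$. This proves (7.4).

*Step 3.* By (R2), $B\psi=\operatorname{Op}(\tilde P_{\mathcal X})\psi+o(1)$. On $S^*M$ we have $0\le1-\tilde P_{\mathcal X}\le1-\Theta+\Theta'$. So (W1), (4.1) and (7.4) give
$$\|\psi-B\psi\|_G^2\le e^{C_3A}\,m(1-\Theta)+C_2e^{-AP_0/s}\|\psi\|_G^2+o_*(1).$$

Now write $\psi=B^k\psi+\sum_{j<k}B^j(\psi-B\psi)$. By (7.3) and $\|B^k\|\to0$,
$$\|\psi\|_G^2\le C_4\|\psi-B\psi\|_G^2+o_*(1),\qquad C_4=k^2C_1^{2k}.$$
Choose $A$ so that $C_4C_2e^{-AP_0/s}\le\frac12$. Since $\|\psi\|_G^2\ge1-o(1)$, we get
$$\tfrac12\le C_4e^{C_3A}\,m(1-\Theta)+o_*(1).$$
Let $h\to0$ and then $R\to\infty$. The constants $C_1,\dots,C_4$ and $A$ do not depend on $\psi$, nor on the choice of $\nu$-cutoff. ∎

Case I of Proposition 7.1 is **Theorem A**. ∎

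### 7.4 Proof of Theorem C

We show that no family $\psi$ as in Case II exists. Suppose there is one. By (4.4) with $f=1$, we have $m(1-w_t)=o(1/\ell)$ for each fixed $t>0$. Using (4.4) again,
$$m\big((1-w_{2t})\circ g^{-t}\big)=m\big(w_t(1-w_{2t})\big)+o(1/\ell)=o(1/\ell).$$
The support of $1-P_W$ in $S^*M$ is compact and disjoint from $\mathcal N$. For large $t$, the function $(1-w_{2t})\circ g^{-t}$ is therefore bounded below there by a positive constant. Hence $m(1-P_W)=o(1/\ell)$.

Put $\theta_j=\prod_{i=1}^jP_W\circ g^{-in_0}$, so that $\theta_0=1$ and $\theta_n=\Theta$. By (4.4), uniformly for $j<n$,
$$m(\theta_{j+1})=m(w_{n_0}P_W\theta_j)+o(1/\ell)\ge m(\theta_j)-o(1/\ell).$$
Thus $m(\Theta)\to1$, which contradicts Proposition 7.1.

It follows that $\|u\|\le C\ell h^{-1}\|(\mathcal P-\frac12)u\|$ for $z=\frac12$ and small $h$. The operator $\mathcal P-\frac12$ is Fredholm of index zero, so it is invertible. Taking $h=1/\tau$ gives the theorem for real $\tau$.

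Replacing $\tau$ by $\tau+i\tau'$ with $|\tau'|\le1$ changes $-\Delta-2ia\tau-\tau^2$ by a bounded operator of norm $O(\tau|\tau'|)$. A Neumann series gives the stated region. ∎
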